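\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\p}{\partial}
\newcommand{\var}{\varepsilon}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\Assb}{\mathcal{A}\mathit{ssb}}
\newcommand{\LB}{\mathcal{L}\mathit{ieb}}
\newcommand{\wLB}{\widehat{\LB}}
\newcommand{\Ch}{\mathit{Chains}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\sq}{\mathrm{sq}}
\newcommand{\val}{\operatorname{val}}

\begin{document}
\sloppy

\title[One step quantization of Lie bialgebras]{An explicit one step quantization\\ of Lie bialgebras of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
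We give an explicit universal formula for the quantization of Lie bialgebras which contains no graphs with wheels, and therefore holds in any dimension, finite or infinite. Its weights are the configuration space integrals of Merkulov and Willwacher, taken with a Gaussian propagator.

The formula extends to a formality map, that is, to all strongly homotopy Lie bialgebras. This proves a corrected version of a conjecture of Merkulov and Willwacher, and we show that a correction is needed.

We also solve their problem of finding an explicit wheel-free isomorphism between the props of quantizable and of ordinary Lie bialgebras. It follows that, contrary to another of their conjectures, the quantization of quantizable Lie bialgebras is not unique up to homotopy.
\end{abstract}
\maketitle
\tableofcontents

\section{\bf Introduction}

\subsection{The quantization problem for Lie bialgebras}
Drinfeld \cite{Dr} asked whether every Lie bialgebra $\fg$ is the classical limit of a Hopf algebra structure on $\odot^\bullet\fg[[\hbar]]$ given by universal formulae. Etingof and Kazhdan \cite{EK} proved that it is. Other proofs are due to Tamarkin \cite{Ta} and \v{S}evera \cite{Se}, and universal quantizations were classified in \cite{MW2}. These constructions work in any dimension and take a Drinfeld associator as input. They do not give an analogue of Kontsevich's formula \cite{Ko}, a sum over graphs in which every coefficient is an integral.

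Such a formula was proposed by Shoikhet \cite{Sh1}, with a singular propagator, and established by Merkulov and Willwacher \cite{MW1}, with smooth ones. Their construction has two steps. A Lie bialgebra is first turned into a {\em quantizable} one, whose defining relations carry infinitely many transcendental corrections. The latter is then quantized by integrals over configurations of points in a three-dimensional space. The first step uses graphs with wheels (directed cycles). Wheels are traces, so the formula of \cite{MW1} is confined to finite dimensions. To our knowledge this restriction has not been removed since.

\subsection{Quantization in arbitrary dimension}\label{s:formula}
Let $\cG_{k;m,n}$ be the finite set of directed graphs without multiple edges which have $n$ numbered white in-vertices, $m$ numbered white out-vertices and black vertices $1,\dots,k$, subject to two conditions:
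\begin{itemize}
\item every edge is an {\em in-leg} (from an in-vertex to a black vertex), an {\em out-leg} (from a black vertex to an out-vertex), or an {\em internal edge} $u\to v$ with $u<v$;
\item every black vertex is at least trivalent and has both an incoming and an outgoing edge.
\end{itemize}
Give the in-vertices $x$-coordinates $x^0_1<\dots<x^0_n$ and height $t=0$. Give the out-vertices $y$-coordinates $y^0_1<\dots<y^0_m$ and height $t=\infty$. Put the black vertex $v$ at $(x_v,y_v,t_v)$, where $0<t_1<\dots<t_k$. For an edge $e=(u\to v)$ set
\begin{equation}\label{e:prop}
\om'_e=\ga\Big(\frac{x_v-x_u}{t_v-t_u}\Big),\qquad
\om''_e=\ga\Big(\frac{y_v-y_u}{1/t_v-1/t_u}\Big),\qquad
\ga(s):=\frac{e^{-s^2}ds}{\sqrt\pi}.
\end{equation}
We call the two fractions the $x$-{\em slope} and the $y$-{\em slope} of $e$. Let $\om_e$ be $\om'_e$ for an in-leg, $\om''_e$ for an out-leg, and $\om'_e\wedge\om''_e$ for an internal edge. For $m+n\geq3$ define
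\begin{equation}\label{e:W}
\cW_{m,n}=\sum_{k\ge0}\ \sum_{\Ga\in\cG_{k;m,n}}W_\Ga\,\Ga,\qquad
W_\Ga=\int_{0<t_1<\dots<t_k}\int_{x,y\in\R^k}\ \bigwedge_e\om_e ,
\end{equation}
with signs as in \S\ref{s:forms}. Each $W_\Ga$ is a differential form in the positions of the white vertices. If $m+n=3$ it is a number, which vanishes unless all black vertices are trivalent.

Let $\Assb$ and $\LB$ be the props of associative bialgebras and of Lie bialgebras, and let $\cD$ be the polydifferential functor of \cite{MW2}, recalled in \S\ref{s:D}.

\subsubsection{\bf Theorem}\label{t:A}
{\em The integrals $W_\Ga$ converge absolutely, and the product $\cW_{1,2}$ and the coproduct $\cW_{2,1}$ define a morphism of props
$$\Assb\longrightarrow\cD\wLB.$$
For every real Lie bialgebra $\fg$, of finite or infinite dimension, these two series make $\odot^\bullet\fg[[\hbar]]$ into a quantized universal enveloping algebra with classical limit $\fg$.}

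\smallskip

The forms (\ref{e:prop}) are those of \cite[\S6.4]{MW1} for the angular density proportional to $e^{-\cot^2\theta}/\sin^2\theta$, which is flat at $\theta=0,\pi$ instead of having compact support. With this choice the corrections to the relations of $\LB$ vanish, so that no first step is needed. The reason is an identity $\al\wedge\al=0$ between forms in Schwinger parameters (Lemma \ref{l:van}). It was conjectured by Gaiotto, Kulp and Wu \cite{GKW} and proved by Balduf and Gaiotto \cite{BG} and by Wang and Williams \cite{WW}. We apply it with the squared height differences in the role of Schwinger parameters.

\subsection{Strongly homotopy Lie bialgebras}
Let $\Assb_\infty$ be a minimal resolution of $\Assb$ as constructed by Markl (see \S\ref{s:markl}), with generators $\xi^m_n$. The forms $\cW_{m,n}$ live on the bipermutahedra $P_{m,n}$. Conjecture 6.6.1 of \cite{MW1} predicts that integrating such forms over $P_{m,n}$ gives a morphism out of $\Assb_\infty$. We prove this with a correction term.

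\subsubsection{\bf Theorem}\label{t:B}
{\em There is a prop $\cK$ in semialgebraic sets, glued from products of bipermutahedra, on whose cells the series $\cW_{m,n}$ induce a form $\cW$ with the following properties.
\begin{itemize}
\item[(i)] The dg prop $\Ch(\cK)$ is a resolution of $\Assb$, and integration of $\cW$ is a morphism of dg props $\Phi:\Ch(\cK)\to\cD\wLB_\infty$.
\item[(ii)] There are finite chains $\kappa_{m,n}$, supported on decomposable cells of $\cK$, such that
\begin{equation}\label{e:F}
\xi^m_n\ \longmapsto\ \Phi\big([P_{m,n}]+\kappa_{m,n}\big)=\pm\int_{P_{m,n}}\cW_{m,n}\ \pm\int_{\kappa_{m,n}}\cW
\end{equation}
is a morphism of dg props $\Assb_\infty\to\cD\wLB_\infty$. The part of (\ref{e:F}) with one black vertex is $\pm\frac1{m!\,n!}$ times the graph in which this vertex is joined once to every white vertex.
\item[(iii)] One can take $\kappa_{m,n}=0$ if $m=1$, $n=1$ or $m=n=2$.
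\end{itemize}}

A morphism as in (ii) is a {\em universal formality map} in the sense of \cite{MW2}. By the results of that paper it yields, for any graded vector space $V$, a $\mathcal{L}ie_\infty$ quasi-isomorphism between the deformation complex of the zero Lie bialgebra structure on $V$ and the Gerstenhaber--Schack complex of $\odot^\bullet V$. The chain $\kappa_{m,n}$ is the same for all graphs. In \S\ref{s:sharp} we write down $\kappa_{2,3}$ and show that it cannot be dropped.

\subsection{Quantizable Lie bialgebras}
Let $\wLB^{\rm quant}_\infty$ be the dg prop of strongly homotopy quantizable Lie bialgebras associated in \cite{MW1} with a propagator $\om_g$. The next result solves the problem posed at the end of \cite[\S5.6]{MW1}.

\subsubsection{\bf Theorem}\label{t:C}
{\em For every $\om_g$ there is an isomorphism of dg props $\wLB^{\rm quant}_\infty\to\wLB_\infty$ given by explicit integrals attached to graphs without wheels.}

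\smallskip

As a consequence, Conjecture 5.6.1(ii) of \cite{MW1} is false (Corollary \ref{c:conj}).

Our weights are real numbers. We make no claim about their arithmetic, and we do not identify the associator to which they correspond. The map $\Phi$ involves no choices, but the chains $\kappa_{m,n}$ are found by induction, as is the differential of $\Assb_\infty$ itself.

\subsection{Structure of the paper}
\S2 fixes conventions on graphs and permutahedra. In \S3 we determine the differential and the boundary values of $\cW_{m,n}$, following Kontsevich's method \cite{Ko}. Theorems \ref{t:A}, \ref{t:B} and \ref{t:C} are proved in \S4, \S5 and \S6. Appendix A contains two analytic lemmas. The proofs of the first two theorems do not use the theorems of \cite{MW1}.

\subsection{Some notation}
The ground field is $\R$, and $[n]=\{1,\dots,n\}$. An element of a prop has {\em type} $(m,n)$ if it has $m$ outputs and $n$ inputs. Differentials have degree $+1$, so a $j$-dimensional chain has degree $-j$. We write $\LB_\infty$ for the minimal resolution of $\LB$, and a hat for the completion by the number of vertices. Section numbers in \cite{MW1} refer to the arXiv version.

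\section{\bf Graphs and permutahedra}

\subsection{The polydifferential prop}\label{s:D}
Consider graphs as in \S\ref{s:formula}, but with unnumbered black vertices and possibly multiple edges, and still without wheels. To fix signs, we regard a graph as a monomial in anticommuting symbols: $\nu_v$ of degree $3$ for each black vertex, and $\ell_e$ of degree $-1$ for each leg. Internal edges are even, of degree $-2$. Thus $|\Ga|=\sum_v(3-\val v)$. The differential $\delta$ is the odd derivation $\nu_v\mapsto\sum\nu_v\nu_{v'}$, where the sum runs over the splittings of $v$ into an edge $v\to v'$ whose ends satisfy the condition on black vertices.

The space $\cD\wLB_\infty(m,n)$ is spanned by pairs $(M,\Ga)$, where $\Ga$ is such a graph and $M$ is an $m\times n$ matrix of non-negative integers. Infinite series in $\Ga$ are allowed. Horizontal composition is given by direct sum and disjoint union. The vertical composition $(M',\Ga')\circ(M,\Ga)$ has matrix $M'M$ and is the sum of all ways to do the following.
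\begin{itemize}
\item Glue some out-legs of $\Ga$ to in-legs of $\Ga'$ at the white vertex with the same number, replacing each product $\ell_{out}\ell_{in}$ by an internal edge.
\item Move each remaining out-leg of $\Ga$ from its vertex $w$ to an out-vertex $j$ of $\Ga'$, with coefficient $M'_{jw}$.
\item Move each remaining in-leg of $\Ga'$ from its vertex $w$ to an in-vertex $i$ of $\Ga$, with coefficient $M_{wi}$.
\end{itemize}
The matrix is suppressed in \cite{MW1,MW2}; we need it to keep track of horizontal compositions. In $\cW_{m,n}$ all its entries are $1$. The prop $\cD\wLB$ is the quotient of the degree zero part by the image of $\delta$.

These rules are the Leibniz rule for the following action on $\odot^\bullet V$, where $V$ is a $\LB_\infty$-algebra. Each in-leg at $i$ removes one factor from the $i$-th argument, in all possible ways. The black vertices act on the removed factors by the operations of $V$. What is left of the arguments is mapped by the algebra morphism $(\odot^\bullet V)^{\otimes n}\to(\odot^\bullet V)^{\otimes m}$ induced by $M$. Finally each out-leg at $j$ multiplies the $j$-th tensor factor. No traces occur, so $\dim V$ is arbitrary.

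\subsection{Permutahedra}\label{s:perm}
For a non-empty finite set $X$ of positive variables let $P_X$ be the permutahedral compactification of $\R_{>0}^X/\R_{>0}$. This is a compact semialgebraic manifold with corners, homeomorphic to a ball. Every ordering $a_1,\dots,a_M$ of $X$ gives a chart $[0,\infty)^{M-1}$ with coordinates $z_i=a_i/a_{i+1}$. The facets $F_S\cong P_S\times P_{X\setminus S}$ are indexed by the non-empty proper subsets $S\subset X$. One reaches $F_S$ by multiplying the variables in $S$ by $\var\to0$. For $\emptyset\ne Y\subset X$ the forgetful map $P_X\to P_Y$ is monomial in these charts.

Squaring all variables gives a semialgebraic homeomorphism $\sq$ of $P_X$ which commutes with the forgetful maps. We call a form $\beta$ {\em tame} if it is smooth on the interior and $\sq^*\beta$ extends continuously to $P_X$. The same definition applies to products of permutahedra. Tame forms can be multiplied, restricted to facets and pulled back along forgetful maps.

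We use the semialgebraic chains of \cite{HLTV}. Such a chain is a finite combination of currents of integration over disjoint bounded oriented semialgebraic manifolds, and it has finite mass. These chains compute singular homology and admit push-forwards and an associative, graded commutative cross product. A set of dimension less than $j$ carries no non-zero $j$-chains. For tame $\beta$ we put $\int_c\beta:=\int_{\sq^{-1}_*c}\sq^*\beta$. If $d\beta$ is tame as well, Stokes' formula holds. To see this, cut the chain into pieces lying in charts and translate $\sq^*\beta$ by $(\var,\dots,\var)$. The resulting smooth forms and their differentials converge uniformly on compact sets.

\subsection{Bipermutahedra and fractions}\label{s:frac}
Let $N=N_{m,n}$ be the set of {\em gaps}
$$x^0_{i+1}-x^0_i\quad(1\le i<n),\qquad (y^0_{j+1}-y^0_j)^{-1}\quad(1\le j<m).$$
Put $P_{m,n}:=P_N$, and let $P_{1,1}$ be a point. The interior of $P_{m,n}$ is the space of positions of the white vertices, modulo translations and the dilations $(x,y)\mapsto(\lambda x,\lambda^{-1}y)$. The space $P_{m,n}$ is the bipermutahedron of \cite{Ma2} and \cite[Appendix B]{MW1}.

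Let $S\subset N$. An {\em $x$-block} of $S$ is a maximal interval $A\subset[n]$ all of whose inner gaps lie in $S$. A {\em $y$-block} is a maximal interval $B\subset[m]$ none of whose inner gaps lies in $S$. Let $p$ and $q$ be the numbers of $x$-blocks and $y$-blocks. Given elements $f_A$ of type $(q,\#A)$ and $f^B$ of type $(\#B,p)$ in a prop, their {\em fraction} \cite{Ma1}
$$\frac{\prod_Bf^B}{\prod_Af_A}$$
is the element of type $(m,n)$ obtained by joining the $B$-th output of $f_A$ to the $A$-th input of $f^B$, for all $A$ and $B$. For $\emptyset\neq S\neq N$ there is a map
$$a_S:F_S\longrightarrow\prod_AP_{q,\#A}\times\prod_BP_{\#B,p}.$$
Its $A$-th component remembers the $x$-gaps inside $A$ and the $y$-gaps in $S$. Its $B$-th component remembers the $y$-gaps inside $B$ and the $x$-gaps not in $S$.

\section{\bf The Gaussian propagator}

\subsection{A vanishing lemma}
Let $E$ be a finite set and $L\subset\R^E$ an oriented linear subspace of codimension $c$. Then
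$$\al_L:=\int_{x\in L}\ \bigwedge_{e\in E}\ga(x_e/\sigma_e)$$
is a $c$-form in the variables $\sigma\in\R^E_{>0}$. For a connected graph $C$ with edge set $E$ we write $\al_C:=\al_L$, where $L$ consists of the vectors $(x_v-x_u)_{u\to v}$. In this case $c$ is the loop number of $C$.

\subsubsection{\bf Lemma \cite{BG,WW}}\label{l:van}
{\em If $c=0$, then $\al_L=\pm1$. If $c>0$, then $\al_L\wedge\al_L=0$.}

\smallskip

We include a short proof, which is the Pfaffian argument of \cite{BHP,BH}.

\begin{proof}
The first claim is clear. For the second, we may apply a diagonal matrix to $L$ and so work at the point $\sigma=(1,\dots,1)$. There $d(x/\sigma)=dx-\Lambda x$, where $\Lambda=\mathrm{diag}(d\sigma_e)$ is a symmetric matrix of $1$-forms with $\Lambda^2=0$. In an orthonormal basis adapted to $L\oplus L^\perp$ write
$\Lambda=\left(\begin{smallmatrix}A&B^t\\ B&D\end{smallmatrix}\right)$. Then $BB^t=-D^2$.

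Only terms containing the volume form of $L$ contribute to $\al_L$. Hence $\al_L$ is a constant multiple of the Gaussian average of $\bigwedge_{i=1}^c(Bx)_i$ over $x\in L$. By Wick's formula this average is zero for odd $c$, and a multiple of $\mathrm{Pf}(BB^t)$ for even $c$. In the latter case $\al_L\wedge\al_L$ is a multiple of $\det(D^2)$. The entries of $D$ are odd, so cyclicity of the trace gives $\mathrm{tr}\,D^{2j}=-\mathrm{tr}\,D^{2j}=0$ for all $j\ge1$. The entries of $D^2$ commute, so Newton's identities give $\det(D^2)=0$.
\end{proof}

\subsection{From graphs to differential forms}\label{s:forms}
Let $\int_v$ denote integration over $(x_v,y_v,t_v)$. We treat it as an odd operator which acts from the left, with the orientation $dx_v\,dy_v\,dt_v$. The precise meaning of a summand in (\ref{e:W}) is
\begin{equation}\label{e:signs}
W_\Ga\,\Ga:=\prod_{v}\Big(\int_v\nu_v\Big)\ \prod_{e\ \rm internal}\om_e\ \prod_{e\ \rm leg}(\om_e\ell_e),
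\end{equation}
integrated over $0<t_1<\dots<t_k$. All factors are even, so their order is irrelevant. The rule is compatible with the gluing of legs, because
\begin{equation}\label{e:glue}
(\om''_e\ell_{out})(\om'_e\ell_{in})=\om'_e\wedge\om''_e\ \ell_{out}\ell_{in}.
\end{equation}
For a graph with a multiple edge the integrand would vanish.

Put $t_0=0$, $h_v=t_v-t_{v-1}$ and $H=\{h_1,\dots,h_k\}$. The slopes are invariant under translations of $x$ and $y$ and under $(x,y,t)\mapsto(\lambda x,\lambda^{-1}y,\lambda t)$. Therefore
$$\Omega_\Ga:=\int_{x,y\in\R^k}\bigwedge_e\om_e$$
is a closed form of degree $\sum_v\val v-2k$ on the interior of $P_{H\sqcup N}$. By Lemma \ref{l:smooth} it extends smoothly to $P_{H\sqcup N}$. The weight $W_\Ga$ is its integral along the fibres of $\pr:P_{H\sqcup N}\to P_N$, and has degree $-|\Ga|$.

If $m=n=1$ and $k\geq1$, then $\Omega_\Ga$ has degree at least $k$ on a space of dimension $k-1$. Hence
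\begin{equation}\label{e:11}
\Omega_\Ga=0\quad\text{for all }\Ga\in\cG_{k;1,1},\ k\ge1.
\end{equation}
Accordingly we let $\cW_{1,1}$ be the identity.

\subsection{Restrictions to facets}
Fix a facet $F_{S'}$ of $P_{H\sqcup N}$ and put $S=S'\cap N$. Let $r\geq0$ be maximal with $h_1,\dots,h_r\in S'$, and put $R=S'\cap\{h_{r+1},\dots,h_k\}$. Call the black vertices $1,\dots,r$ {\em lower} and the others {\em upper}.

We say that $\Ga$ {\em splits} if no component of the subgraph spanned by the in-vertices and the lower vertices meets two $x$-blocks of $S$, and no component of the subgraph spanned by the out-vertices and the upper vertices meets two $y$-blocks. In this case every lower vertex belongs to a unique $x$-block and every upper vertex to a unique $y$-block.

For a split graph, let $\Ga_A$ be the graph of type $(q,\#A)$ formed by $A$, its lower vertices and all edges at these lower vertices. An edge which leads to $B$, or to an upper vertex of $B$, becomes an out-leg at $B$. Define $\Ga^B$, of type $(\#B,p)$, symmetrically.

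\subsubsection{\bf Proposition}\label{p:facet}
{\em The restriction of $\Omega_\Ga$ to $F_{S'}$ vanishes unless $\Ga$ splits. Suppose that $\Ga$ splits.
\begin{itemize}
\item[(a)] If $R=\emptyset$, the restriction is obtained by integrating the product of the integrands of all $\Ga_A$ and $\Ga^B$ over $x$ and $y$. In particular it is $\pm\bigwedge_A\Omega_{\Ga_A}\wedge\bigwedge_B\Omega_{\Ga^B}$.
\item[(b)] If $R\neq\emptyset$, the restriction is a pullback under the map which forgets the variables in $R$.
\end{itemize}}

\begin{proof}
Multiply the variables in $S'$ by $\var$. We must find the limit of $\Omega_\Ga$ on the hypersurfaces $\var=\mathrm{const}$ as $\var\to0$. The white vertices are at
$$x^0_i=\bar x_A+\var\tilde x_i\quad(i\in A),\qquad y^0_j=\var^{-1}\bar y_B+\tilde y_j\quad(j\in B).$$
The lower vertices have heights $\var t_v$. The heights of the upper vertices have positive limits which do not depend on $R$.

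Suppose that $\Ga$ does not split. Then there is a path between two $x$-blocks along which all $t_v-t_u$ are $O(\var)$, or a path between two $y$-blocks along which all $1/t_u-1/t_v$ are $O(1)$. In both cases, at every point of the domain of integration some slope exceeds $\mathrm{const}/\var$ in absolute value. The Gaussian factor then dominates all powers of $1/\var$, and the limit is zero.

If $\Ga$ splits, we make the orientation preserving substitution
$$(x_v,y_v)=\begin{cases}(\bar x_A+\var\tilde x_v,\ \var^{-1}\tilde y_v)&\text{for a lower vertex of }A,\\
(\tilde x_v,\ \var^{-1}\bar y_B+\tilde y_v)&\text{for an upper vertex of }B.\end{cases}$$

Let $R=\emptyset$. Then every slope tends to the corresponding slope in $\Ga_A$ or $\Ga^B$. In particular, for an edge from a lower vertex of $A$ to an upper vertex of $B$, the $y$-slope tends to that of an out-leg of $\Ga_A$, and the $x$-slope tends to that of an in-leg of $\Ga^B$. The slopes are affine functions of the integration variables, with coefficients smooth at $\var=0$. The limiting affine map is injective, since every black vertex has incoming and outgoing edges. So we may pass to the limit under the integral, which proves (a).

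Let $R\neq\emptyset$. Call an edge $u\to v$ between upper vertices {\em collapsing} if $h_{u+1},\dots,h_v\in R$, and put $\sigma_e=h_{u+1}+\dots+h_v$ for such an edge. Let $C$ run over the components of the graph formed by the upper vertices and the collapsing edges. Choose a root $o\in C$, let $t$ be its limiting height, and for the other vertices of $C$ substitute
$$\tilde x_v=\tilde x_o+\var\,\xi_v,\qquad \tilde y_v=\tilde y_o-\var\,t^{-2}\eta_v\qquad(\xi_o=\eta_o=0).$$
The two slopes of a collapsing edge tend to $(\xi_v-\xi_u)/\sigma_e$ and $(\eta_v-\eta_u)/\sigma_e$. The limits of all other slopes are independent of $\xi$, $\eta$ and $R$. The limiting affine map is again injective. Hence the restriction equals
$$\pm\bigwedge_C(\al_C\wedge\al_C)\wedge\Omega',$$
where $\Omega'$ does not involve $R$. By Lemma \ref{l:van} each factor $\al_C\wedge\al_C$ is a constant. This proves (b).
\end{proof}

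\subsection{The structure equations}
We regard $\cW_{m,n}$ as a form of total degree zero with values in $\cD\wLB_\infty(m,n)$.

\subsubsection{\bf Theorem}\label{t:W}
{\em The coefficients of $\cW_{m,n}$ are tame forms on $P_{m,n}$, and
\begin{align}
(d+\delta)\,\cW_{m,n}&=0,\label{e:closed}\\
\cW_{m,n}\big|_{F_S}&=a_S^*\ \frac{\prod_B\cW_{\#B,p}}{\prod_A\cW_{q,\#A}}\qquad\text{for every facet }F_S.\label{e:fact}
\end{align}}

\begin{proof}
Tameness follows from Lemmas \ref{l:smooth} and \ref{l:fibre}. By the second of them, the left side of (\ref{e:fact}) is the sum of the fibre integrals over the facets $F_{S'}$ with $S'\cap N=S$. Likewise $dW_\Ga$ is a sum over the facets with $S'\cap N=\emptyset$ or $S'\supset N$.

Suppose that $R\ne\emptyset$. The map which forgets $R$ commutes with $\pr$, and its fibres have positive dimension unless $S'=R$ consists of one element. By Proposition \ref{p:facet}(b), the only facets with $R\neq\emptyset$ which can contribute are therefore $S'=\{h_v\}$, $v\ge2$.

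To prove (\ref{e:fact}) it remains to sum Proposition \ref{p:facet}(a) over $r$ and $\Ga$. A split graph is the same as the following data: the graphs $\Ga_A$ and $\Ga^B$; a shuffle of the vertices of the $\Ga_A$; a shuffle of the vertices of the $\Ga^B$; and a summand in the fraction of these graphs, computed by the rules of \S\ref{s:D}. The sums over shuffles assemble the domains of integration into the product of the domains for the individual $\Ga_A$ and $\Ga^B$. By (\ref{e:signs}) and (\ref{e:glue}) no signs arise. Factors of type $(1,1)$ are accounted for by (\ref{e:11}). This proves (\ref{e:fact}).

We turn to (\ref{e:closed}). If $R=\emptyset$ and $S=\emptyset$, then all $\Ga_A$ have type $(1,1)$ and one of them has a black vertex. If $R=\emptyset$ and $S=N$, the same holds for the $\Ga^B$. By (\ref{e:11}) these facets contribute nothing.

There remain the facets $h_v=0$ with $v\geq2$. Put $u=v-1$. Stokes' formula amounts to differentiating the characteristic function of the domain. So the contribution of this facet to $d\cW_{m,n}$ is obtained by inserting $\mathrm{Dirac}(h_v)\,dh_v$ in front of the integrand in (\ref{e:signs}). If $u$ and $v$ are not joined by an edge, then exchanging their numbers reverses the sign of $dh_v$, and these terms cancel.

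If there is an edge $e=(u\to v)$, then near the facet its slopes are $(x_v-x_u)/h_v$ and $-t_ut_v(y_v-y_u)/h_v$. Hence $\int_v\mathrm{Dirac}(h_v)\,dh_v\wedge\om_e=-1$. The remaining factors become those of the contracted graph $\Ga/e$. Moving $\int_v$ past $\nu_v$ gives one more sign, so the net effect is to replace $(\int_u\nu_u)(\int_v\nu_v)\,\om_e$ by $\int_u\nu_u\nu_v$. On the other hand,
$$\delta\Big(\int_u\nu_u\Big)=-\int_u\sum\nu_u\nu_v .$$
The pairs $(\Ga,e)$ for which $\Ga/e$ has no multiple edges correspond bijectively to graphs in $\cG_{k-1;m,n}$ with a splitting of one vertex. The other pairs contribute zero. Therefore $d\cW_{m,n}=-\delta\cW_{m,n}$.
\end{proof}

\section{\bf An explicit formula for quantization of Lie bialgebras}

\subsection{The terms with one black vertex}\label{s:one}
Let $\Ga\in\cG_{1;m,n}$ have degree $3-m-n$. It has $m+n$ legs, so its black vertex is joined to every white vertex. Use the symmetries to put this vertex at $(0,0,1)$. Then the slopes are $-x_i^0$ and $-y_j^0$, and
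\begin{equation}\label{e:one}
\int_{P_{m,n}}W_\Ga=\pm\frac1{m!\,n!}.
\end{equation}
The signs of the bracket and of the cobracket can be changed independently by automorphisms of $\LB$. We fix them so that the one-vertex terms of $\cW_{1,2}$ and $\cW_{2,1}$ are $+\frac12$ times the bracket and the cobracket.

\subsection{Proof of Theorem \ref{t:A}}
Absolute convergence is part of Lemma \ref{l:smooth}. Put $\mu=\cW_{1,2}$ and $\Delta=\cW_{2,1}$. For $m+n=4$ the space $P_{m,n}$ is an interval. By (\ref{e:fact}) the values of $\cW_{m,n}$ at its two ends are
$$\begin{array}{lll}
\mu(\mu\otimes1),&\ \mu(1\otimes\mu)&\text{ in type }(1,3),\\
(\Delta\otimes1)\Delta,&\ (1\otimes\Delta)\Delta&\text{ in type }(3,1),\\
\Delta\mu,&\ (\mu\otimes\mu)\circ(23)\circ(\Delta\otimes\Delta)&\text{ in type }(2,2).
\end{array}$$
By (\ref{e:closed}) their difference is $\pm\delta\int_{P_{m,n}}\cW_{m,n}$, which is zero in $\cD\wLB$. This proves the first statement.

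Now let $\fg$ be a Lie bialgebra. The relations of $\LB$ are homogeneous in the number $b$ of brackets and in the number $c$ of cobrackets, so we may multiply each graph by $\hbar^c$. A graph with a black vertex has at least one out-leg, hence at least $1+b-c$ in-legs. For given arguments and given $c$, only finitely many graphs therefore act non-trivially. We obtain a bialgebra structure $(*,\Delta)$ on $\odot^\bullet\fg[[\hbar]]$.

Consider a graph of type $(1,2)$ or $(2,1)$ with $k\ge1$ in which some white vertex has no legs. Its weight vanishes by (\ref{e:11}). It follows that the undeformed unit and counit are a unit and a counit for the new structure.

In a graph of type $(2,1)$ the first black vertex has a single input, since there are no multiple edges. So it is a cobracket, and $\Delta$ is undeformed modulo $\hbar$. For $f,g\in\fg$, counting legs shows that only graphs with $k\le1$ contribute to $f*g$ modulo $\hbar$. The same holds for $\Delta f$ modulo $\hbar^2$, because the only other candidate has a double edge. By \S\ref{s:one},
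$$f*g-g*f\equiv[f,g]\pmod\hbar,\qquad (\Delta-\Delta^{op})f\equiv\hbar\,\delta_\fg(f)\pmod{\hbar^2},$$
where $\delta_\fg$ is the cobracket. The reduction modulo $\hbar$ is thus a connected cocommutative bialgebra whose Lie algebra of primitive elements is $\fg$. It is $U(\fg)$ by the Milnor--Moore theorem. A formal bialgebra deformation of a Hopf algebra has an antipode, which completes the proof. \hfill$\square$

\section{\bf An explicit formality map}

\subsection{Minimal resolutions of $\Assb$}\label{s:markl}
Let $\cF$ be the free prop on generators $\xi^m_n$ of type $(m,n)$ and degree $3-m-n$, without symmetries, where $m,n\geq1$ and $m+n\ge3$. Up to signs it has a basis of directed graphs, which we call {\em schemes} to distinguish them from the graphs of \S\ref{s:D}. The {\em genus} of a scheme is its first Betti number. Its {\em path matrix} counts the directed paths from each input to each output. There are only finitely many schemes with a given path matrix \cite{MaVo}. We use two results of Markl \cite{Ma1}; see also \cite{MaVo}.
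\begin{itemize}
\item[(M1)] There is a differential $\p_0$ on $\cF$ whose cohomology is concentrated in degree zero. The element $\p_0\xi^m_n$ is the sum, with signs, of the two-vertex trees of type $(m,n)$, with legs in the standard order, in which the lower vertex has one output or the upper vertex has one input.
\item[(M2)] There is a differential $\p=\p_0+\p_+$, where $\p_+$ raises the genus, which makes $\cF$ a resolution of $\Assb$ and sends the three generators with $m+n=4$ to the three defining relations, up to sign.
\end{itemize}
The differential in (M2) can be taken to preserve path matrices. Indeed, each step of its inductive construction solves a linear equation in a complex which splits according to path matrices. By $\Assb_\infty$ we mean $(\cF,\p)$ for any $\p$ with these properties.

\subsection{A prop glued from bipermutahedra}
The maps $a_S$ involve diagonals and are not cellular. This is the well-known difficulty in describing $\p$; compare \cite{Sh2,SU}. We therefore first glue the cells as they are.

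For a scheme $G$ put $P_G=\prod_vP_{m_v,n_v}$, where $(m_v,n_v)$ is the type of the vertex $v$. Consider a point of $P_G$ whose $v$-th component lies on a facet $F_S$. We identify it with its image under $a_S$ in $P_{G'}$, where $G'$ is obtained from $G$ by substituting the corresponding fraction for $v$ and erasing vertices of type $(1,1)$. Let $\cK$ be the quotient of $\bigsqcup_GP_G$ by these identifications.

The identifications are consistent on all faces. Take the face of $P_{m,n}$ given by a flag $\emptyset=S_0\subset S_1\subset\dots\subset S_l=N$. Substituting fractions in any order gives the same scheme with $l$ levels. Its vertices on level $i$ are the pairs $(A,B)$, where $A$ is an $x$-block of $S_i$ and $B$ is a $y$-block of $S_{i-1}$. The inputs of such a vertex are the $x$-blocks of $S_{i-1}$ in $A$, and its outputs are the $y$-blocks of $S_i$ in $B$. The face is mapped to the corresponding factor by remembering those gaps of $S_i\setminus S_{i-1}$ which lie inside $A$ or $B$.

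Hence $\cK$ is the disjoint union of the interiors of the $P_G$. Substitution preserves the path matrix and increases the number of vertices. So the part of $\cK$ with a given path matrix is built by attaching finitely many balls, in order of decreasing number of vertices. It is a compact semialgebraic set by \cite[Ch.~10, \S3]{vdD}. Composition of schemes makes $\cK$ a prop, and $\Ch(\cK)$ a dg prop.

Substituting a fraction raises the genus by $(p-1)(q-1)$. Thus the cells of genus at least $b$ form a closed subset $\cK^{\ge b}$.

\subsubsection{\bf Proposition}\label{p:K}
{\em For every $b\geq 0$ the homology of $\cK^{\ge b}$ is concentrated in degree zero, and $H_0(\cK)=\Assb$. For suitable orientations, $\p[P_{m,n}]$ is congruent, modulo chains in $\cK^{\geq1}$, to the sum of cells given by $\p_0\xi^m_n$.}

\begin{proof}
A facet which preserves the genus has $p=1$ or $q=1$, so it is mapped to the cell of a tree. A tree of type $(m,n)$ with $l$ vertices has a cell of dimension $m+n-2-l$. Therefore $(\cK^{\ge b},\cK^{\ge b+1})$ is a relative CW complex. The sum over $b$ of the cellular chain complexes is $\cF$, with some differential $\p'$ which is a derivation.

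Only trees with two vertices contribute to $\p'\xi^m_n$. They are precisely the trees in (M1). Each of them comes from one facet, which is mapped homeomorphically onto its cell. So $\p'\xi^m_n$ and $\p_0\xi^m_n$ have the same terms, up to signs.

We choose the orientations by induction on $m+n$ so that $\p'=\p_0$. For $m+n\leq4$ this is immediate. For $m+n>4$, the element $\p'\xi^m_n$ is a $\p_0$-cycle of negative degree. By (M1) it is the boundary of a combination of trees of degree $3-m-n$, that is, of copies of $\xi^m_n$ with permuted legs. The boundaries of different copies have no common terms. Hence $\p'\xi^m_n=\pm\p_0\xi^m_n$, and the sign is fixed by the orientation of $P_{m,n}$.

By (M1), each pair $(\cK^{\ge b},\cK^{\ge b+1})$ now has homology in degree zero only. For a given path matrix the filtration is finite, so the same holds for $\cK^{\geq b}$. Finally, the $0$-cells of $\cK$ span the free prop on a product and a coproduct. The $1$-cells impose the three bialgebra relations. Cells of higher dimension have connected boundaries and do not change $H_0$.
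\end{proof}

\subsection{Proof of Theorem \ref{t:B}}
(i) Let $\cW_G$ be the composition of the forms $\cW_{m_v,n_v}$ along the scheme $G$. It is a tame form on $P_G$ of total degree zero, and $(d+\delta)\cW_G=0$. We write $\cW$ for the collection of these forms. For a $j$-chain $c$ in $P_G$ put
$$\Phi(c)=(-1)^{j(j-1)/2}\int_c\cW_G .$$
By (\ref{e:fact}), a chain in a facet of $P_G$ and its image under the attaching map have the same value of $\Phi$. Every chain in $\cK$ is uniquely a sum of chains carried by open cells, and the attaching maps reduce any chain in $P_G$ to this form. So $\Phi$ is well defined on $\Ch(\cK)$.

The sign in the definition cancels the Koszul sign in Fubini's theorem, so $\Phi$ respects compositions. Stokes' formula gives
$$\int_{\p c}\cW_G=-\int_c\delta\cW_G=(-1)^{j-1}\delta\int_c\cW_G,$$
that is, $\Phi\p=\delta\Phi$. Together with Proposition \ref{p:K} this proves (i).

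(ii), (iii) We construct a morphism of dg props $\iota:\Assb_\infty\to\Ch(\cK)$ with $\iota(\xi^m_n)=[P_{m,n}]+\kappa_{m,n}$. Here $\kappa_{m,n}$ is to lie in the part of $\cK^{\ge1}$ whose path matrix has all entries $1$. This part is empty if $m=1$ or $n=1$.

For $m+n\le4$ we take $\kappa_{m,n}=0$. Let $m+n>4$. The element $\p\xi^m_n$ involves only generators with smaller $m+n$, so
$$z=\iota(\p\xi^m_n)-\p[P_{m,n}]$$
is defined by induction. It is a cycle of positive dimension. Modulo chains in $\cK^{\ge1}$ both of its terms equal $\p_0\xi^m_n$, so $z$ lies in $\cK^{\geq1}$. By Proposition \ref{p:K} we have $z=\p\kappa_{m,n}$ for a chain $\kappa_{m,n}$ of the required kind. The morphism (\ref{e:F}) is $\Phi\circ\iota$.

It remains to compute the terms with one black vertex. Let $G$ be a scheme of type $(m,n)$ with exactly one path from each input to each output. Then $m_v\le m$ and $n_v\le n$ for every vertex $v$. If both equalities hold, then all $mn$ paths pass through $v$, and any further vertex would create an extra path. So $m_v+n_v<m+n$ whenever $G$ has more than one vertex. The one-vertex part of $\cW_G$ is a sum of forms pulled back from the factors $P_{m_v,n_v}$, so it has degree less than $m+n-3$. Hence it integrates to zero over $\kappa_{m,n}$, and (\ref{e:one}) finishes the proof. \hfill$\square$

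\subsection{The correction is necessary}\label{s:sharp}
Five sides of the hexagon $P_{2,3}$ are mapped homeomorphically onto $1$-cells of $\cK$. The sixth is mapped onto the diagonal of the square $P_G=P_{1,3}\times P_{1,3}$, where $G$ is the fraction of two copies of $\xi^1_3$ over three copies of $\xi^2_1$.

The differential $\p\xi^2_3$ displayed at the end of \cite[Appendix B]{MW1} consists of these five cells and of a term given by an $A_\infty$ diagonal. Identify the square with $[0,1]^2$. For $i=0,1$ let $\lambda_i$ be the edge path from $(0,0)$ to $(1,1)$ which contains $\{i\}\times[0,1]$. The possible diagonals are the chains $\lambda_\theta=\theta\lambda_1+(1-\theta)\lambda_0$, $\theta\in\R$. Up to sign, $\kappa_{2,3}$ is the combination of the two halves of the square whose boundary is $\mathrm{diag}-\lambda_\theta$.

\subsubsection{\bf Proposition}
{\em For no value of $\theta$ is $\xi^m_n\mapsto\Phi([P_{m,n}])$ a morphism of dg props.}

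\begin{proof}
If it were, we would have $\int_{\mathrm{diag}-\lambda_\theta}\cW_G=0$. Let $Y$, $J$ and $Z$ be the graphs of type $(1,3)$ which represent the expressions $[1,2,3]$, $[[1,2],3]$ and $[[1,2,3],2]$ in the binary and ternary brackets.

The slopes $s_1>s_2>s_3$ of the in-legs of $Y$ determine a point of $P_{1,3}$, and $\pm W_Y$ is the image of the Gaussian measure on this region. Let $\bar s$ be the mean of the $s_i$. Let $\rho$ and $\phi\in(-\frac\pi6,\frac\pi6)$ be polar coordinates in the plane orthogonal to $(1,1,1)$, so that
$$s_2=\bar s+\sqrt{2/3}\,\rho\sin\phi .$$
The variables $\bar s,\rho,\phi$ are independent, and $\phi$ is a uniformly distributed coordinate on $P_{1,3}$. With $u=\frac12+\frac{3\phi}\pi\in[0,1]$ we have $W_Y=\pm\frac16du$. By (\ref{e:closed}), $W_J=\mathrm{const}\pm\frac16u$.

Let $\Ga$ be $Y$ or $Z$. Consider the graph of type $(2,3)$ formed by $J$ at the first out-vertex and $\Ga$ at the second. Each of its black vertices has one output, whereas every non-trivial term of $\cW_{2,1}$ contains a cobracket. So its coefficient in $\cW_G$ is $\pm W_J(u)\,W_\Ga(u')$. Our assumption therefore gives
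$$\int_0^1(u-\theta)\,W_\Ga=0 .$$
For $\Ga=Y$ this means $\theta=\frac12$.

For $\Ga=Z$, integrate first over the upper vertex. Let $a$ and $b$ be the $x$-slopes of its internal edge and of its in-leg. Then $b=\tau s_2+(1-\tau)a$, where $\tau=t_1/t_2\in(0,1)$. So $(a,b)$ covers once the region in which $b$ lies between $s_2$ and $a$, with an orientation given by the sign of $a-s_2$. Writing $\chi(s)=\int_{-\infty}^s\ga$, we find that the integral is, up to sign,
$$\tfrac12(1-\chi(s_2))^2-\tfrac12\chi(s_2)^2=\tfrac12-\chi(s_2).$$
Thus $W_Z=\pm\frac16f(u)\,du$, where $f(u)$ is the average of $\frac12-\chi(s_2)$ over $\bar s$ and $\rho$. This function is strictly decreasing. Hence $\int_0^1(u-\frac12)W_Z\ne0$, a contradiction.
\end{proof}

\subsubsection{\bf Remark}
The internal edges of the graphs used here form forests. For such graphs the proof of Theorem \ref{t:W} does not need the second part of Lemma \ref{l:van}, and it applies to any even Schwartz probability density. The two obstructions depend continuously on the density in the $L^1$ norm. So the uncorrected formula also fails for the compactly supported propagators of \cite{MW1} which are close to the Gaussian one.

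\section{\bf Quantizable Lie bialgebras}

\subsection{Maurer--Cartan elements in oriented graph complexes}
We recall two constructions from \cite[\S\S3.2--3.4]{MW1}. A smooth top form $\om$ on $S^{d-1}$ with integral $1$ defines a Maurer--Cartan element of the directed graph complex,
$$\Upsilon^\om=\sum_{k\geq2}\sum_\Ga\Big(\int_{\mathrm{Conf}_k(\R^d)/\R_{>0}\ltimes\R^d}\ \bigwedge_e\pi_e^*\om\Big)\Ga .$$
Here $\Ga$ runs over connected directed graphs with $k$ vertices, and $\pi_e$ is the direction of the edge $e$. Next, let $\varpi$ be a closed smooth $(d-1)$-form on $S^{d-1}\times[0,1]$ which restricts to two such forms $\om_0$ and $\om_1$ at the ends. Let $\tilde\pi_e=(\pi_e,\frac{r_e}{1+r_e})$, where $r_e$ is the length of $e$. Then the sums
\begin{equation}\label{e:gauge}
F_k=\sum_\Ga\Big(\int_{\mathrm{Conf}_k(\R^d)/\R^d}\ \bigwedge_e\tilde\pi_e^*\varpi\Big)\Ga,\qquad F_1=\mathrm{id},
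\end{equation}
form a universal isomorphism from the strongly homotopy Lie structure $\Upsilon^{\om_0}$ to $\Upsilon^{\om_1}$.

On the open upper hemisphere use the coordinates $s_i=x_i/x_d$, $i<d$, ordered so as to be positively oriented. A form with Schwartz coefficients in these coordinates extends by zero to a smooth form on $S^{d-1}$. Put
$$\om_0=\ga(s_1)\wedge\dots\wedge\ga(s_{d-1}).$$
Let $\om_1=\om_g$ be any propagator with compact support in the upper hemisphere. Then $\om_g-\om_0$ has integral zero. Integrating in one variable at a time gives a Schwartz form $\psi$ with $d\psi=\om_g-\om_0$. For example, for the product propagators $\om_g=\ga_1(s_1)\wedge\ga_1(s_2)$ of \cite{MW1} one can take
$$\psi=\varphi(s_1)\,\ga_1(s_2)-\varphi(s_2)\,\ga(s_1),\qquad\varphi(s)=\int_{-\infty}^s(\ga_1-\ga).$$
We set $\varpi=\om_0+d(u\psi)$, where $u$ is the coordinate on $[0,1]$.

\subsubsection{\bf Theorem}\label{t:gauge}
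{\em Let $d\ge3$. Then $\Upsilon^{\om_0}$ is the standard Maurer--Cartan element given by the graph with one edge. The isomorphism (\ref{e:gauge}) from it to $\Upsilon^{\om_g}$ involves only graphs without wheels.}

\begin{proof}
Let $\Ga$ be connected, with $k\geq3$ vertices. Fix the heights of the vertices. The integrand for $\Upsilon^{\om_0}$ vanishes unless all edges point upwards. In that case, integration over the other $d-1$ coordinates gives $\pm\al_\Ga^{\wedge(d-1)}$, where $\sigma_e$ is the difference of heights along $e$. By Lemma \ref{l:van} this form is zero unless $\Ga$ is a tree. For a tree it has degree zero, whereas the space of heights modulo translations and dilations has dimension $k-2>0$. So the weight vanishes in all cases. For $k=2$ only a single edge contributes, with weight $1$.

The form $\varpi$ vanishes over the closed lower hemisphere. The edges of a wheel cannot all point upwards, so the integrand in (\ref{e:gauge}) is zero for every graph with a wheel.
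\end{proof}

For $d=2$ the form $\al_\Ga$ is not squared. In that dimension $\Upsilon^{\om_g}$ is indeed not gauge trivial in the oriented graph complex \cite{Sh3,Wi}.

\subsection{Proof of Theorem \ref{t:C}}
Take $d=3$. Consider the completed free prop on skew-symmetric generators of all types $(m,n)$ with $m,n\geq0$. A Maurer--Cartan element without wheels defines a differential on it, by attaching legs to its graphs in all possible ways. The differential is chosen so that the generators form a universal solution $\nu$ of the corresponding Maurer--Cartan equation. The dg props $\wLB_\infty$ and $\wLB^{\rm quant}_\infty$ arise in this way from $\Upsilon^{\om_0}$ and $\Upsilon^{\om_g}$, after dividing by the generators of types $(m,0)$, $(0,n)$ and $(1,1)$; see \cite[\S5.5]{MW1}.

By Theorem \ref{t:gauge}, the series
\begin{equation}\label{e:iso}
\nu^\diamond=\sum_{k\geq1}\frac1{k!}F_k(\nu,\dots,\nu)
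\end{equation}
has its components in $\wLB_\infty$, not just in the wheeled closure. It solves the Maurer--Cartan equation of $\Upsilon^{\om_g}$. Its components of type $(m,0)$ or $(0,n)$ vanish, because a graph without wheels and without input (output) legs has a vertex without inputs (outputs). A graph in $F_k$ has $3(k-1)/2$ edges. After two legs are attached its valencies add up to $3k-1$, so some vertex is less than trivalent. Hence the component of type $(1,1)$ vanishes too.

Sending each generator to the corresponding component of (\ref{e:iso}) therefore defines a morphism of dg props $\wLB^{\rm quant}_\infty\to\wLB_\infty$. It is the identity modulo graphs with more vertices, so it is an isomorphism. \hfill$\square$

\subsubsection{\bf Corollary}\label{c:conj}
{\em The formality maps $\Assb_\infty\to\cD\wLB^{\rm quant}_\infty$ form infinitely many homotopy classes, even if their terms with one black vertex are fixed.}

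\begin{proof}
The isomorphism (\ref{e:iso}) identifies these maps with the formality maps to $\cD\wLB_\infty$, and it does not change the one-vertex terms. By the Main Theorem of \cite{MW2}, the Grothendieck--Teichm\"uller group acts faithfully and transitively on the homotopy classes of the latter. Its infinite pro-unipotent subgroup $GRT_1$ preserves the one-vertex terms.
\end{proof}

Conjecture 5.6.1(ii) of \cite{MW1} predicted a single class. Part (i) of that conjecture becomes, by Theorem \ref{t:C}, a question about the wheeled closure of $\wLB_\infty$. We do not pursue it; the homotopy derivations of this closure were computed by Frost \cite{Fr}.

\appendix
\section{\bf Two analytic lemmas}

\subsection{Lemma on smooth extension}\label{l:smooth}
{\em The form $\Omega_\Ga$ extends smoothly to $P_{H\sqcup N}$, and the integral (\ref{e:W}) converges absolutely.}

\begin{proof}
We have $\Omega_\Ga=\pm\al'\wedge\al''$, where $\al'$ is the integral of $\bigwedge\om'_e$ over $x$ and $\al''$ is the integral of $\bigwedge\om''_e$ over $y$. For $e=(u\to v)$ put $\sigma_e=t_v-t_u$ in the first case and $\sigma_e=1/t_u-1/t_v$ in the second.

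Fix a chart. Write $a\preceq b$ if $a/b$ is a monomial in the coordinates, with non-negative exponents, times a positive smooth function on the chart. Write $a\asymp b$ if $a\preceq b\preceq a$. A sum of variables from $H\sqcup N$ is $\asymp$ to its last term in the ordering of the chart. So any two such sums are comparable. Likewise, a sum of inverse variables is $\asymp$ to the inverse of a single variable.

Consider the edges which enter $\al'$, respectively $\al''$, and merge their white endpoints into one vertex. This gives a connected graph. We claim that it has a spanning tree $T$ with the following properties for every edge $e\notin T$:
\begin{itemize}
\item[(a)] $\sigma_f\preceq\sigma_e$ for all edges $f$ of the cycle in $T\cup\{e\}$;
\item[(b)] if this cycle passes through the white vertex, then $\sigma_e$ is comparable with the distance between any two distinct white vertices.
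\end{itemize}

For $\al'$, all $\sigma_e$ and all distances are sums of variables. A spanning tree which is minimal for $\preceq$ then has both properties.

For $\al''$, call $h_i$ a {\em record} if it comes after $h_1,\dots,h_{i-1}$ in the ordering of the chart. Call $e=(u\to v)$ {\em long} if it is an out-leg or one of $h_{u+1},\dots,h_v$ is a record, and {\em short} otherwise. For a long edge $\sigma_e\asymp1/t_u$. For a short edge $t_u\asymp t_v$ and
$$\sigma_e\asymp(t_v-t_u)/t_u^2\preceq1/t_u .$$
Thus the long edges are comparable with each other and with the distances between out-vertices. The short edges in one component of the graph of short edges are comparable with each other. Take a minimal spanning tree in each such component, contract the components, and add a minimal spanning tree of long edges.

If $e$ is short, its cycle lies in one component, and (a) and (b) are clear. Let $e$ be long. Then (b) holds, and (a) holds for the long edges of its cycle. A short edge $f$ of the cycle lies in a component which contains an endpoint $w$ of a long edge $f'=(u'\to v')$ of the cycle. So
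$$\sigma_f\preceq1/t_w\preceq1/t_{u'}\asymp\sigma_{f'}\preceq\sigma_e,$$
which proves the claim.

Use the slopes $s_f$, $f\in T$, as integration variables. The other slopes are
$$s_e=\sum_f\pm\frac{\sigma_f}{\sigma_e}\,s_f+b_e,$$
where $f$ runs over the other edges of the cycle of $e$. Here $b_e$ is zero or, up to sign, a distance between white vertices divided by $\sigma_e$. By (a) the ratios $\sigma_f/\sigma_e$ are smooth on the chart. By (b) each $b_e$ is either smooth, or a nowhere vanishing smooth function divided by a monomial.

First treat the $b_e$ as independent variables. The integral is then a smooth form which decreases rapidly in $b$ together with all its derivatives, locally uniformly on the chart. Now substitute the functions $b_e$. On compact subsets of the chart each of their derivatives is bounded by a power of $1+|b|$. So the result is smooth, and flat where $b$ is infinite.

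The same estimate shows that, on compact subsets of the chart, the coefficients of the integrand are bounded by a fixed integrable function of the $s_f$. Since $P_{H\sqcup N}$ is compact, the integral converges absolutely.
\end{proof}

\subsection{Lemma on integration along fibres}\label{l:fibre}
{\em Let $N\neq\emptyset$. Over the interior of $P_N$, the map $\pr:P_{H\sqcup N}\to P_N$ is a bundle of compact manifolds with corners. Its fibrewise boundary consists of the facets $F_{S'}$ with $S'\cap N=\emptyset$ or $S'\supset N$. For any smooth form $\Omega$ on $P_{H\sqcup N}$ the fibre integral $\pr_*\Omega$ is tame, and
$$(\pr_*\Omega)|_{F_S}=\sum_{S'\cap N=S}\pr_*(\Omega|_{F_{S'}}).$$
The interiors of all fibres are identified here with $\R^H_{>0}$ and oriented accordingly.}

\begin{proof}
A chart of $P_{H\sqcup N}$ is mapped to a chart of $P_N$ by formulae $Q_j=\prod_{i\in I_j}z_i$, where the $I_j$ are disjoint sets of indices. The facets $z_i=0$, $i\in I_j$, are those which lie over the facet $Q_j=0$. The remaining coordinates correspond to the facets with $S'\cap N=\emptyset$ or $S'\supset N$. This gives the first two statements.

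By a partition of unity we may assume that $\Omega=f\,dz_I$, where $f$ has compact support in the chart. The fibre integral vanishes unless $I$ contains all indices outside the $I_j$ and omits at most one index from each $I_j$. We choose fibre coordinates separately for each $j$.

Suppose that $I$ omits $i_0\in I_j$. Use the other $z_i$, $i\in I_j$, as fibre coordinates, so that $z_{i_0}=Q_j/\prod_{i\ne i_0}z_i$. By dominated convergence the integral is continuous up to $Q_j=0$, where it becomes the integral over the facet $z_{i_0}=0$. On the other facets over $Q_j=0$ the form $\Omega$ restricts to zero.

Suppose that $I_j\subset I$, and pick any $i_0\in I_j$. Then
$$dz_{I_j}=\pm\, dQ_j\wedge\bigwedge_{i\in I_j\setminus\{i_0\}}d\log z_i .$$
On the support of $f$, the volume of the fibre in these logarithmic coordinates is bounded by a power of $2+|\log Q_j|$. After the substitution $Q_j=\rho_j^2$ we have $dQ_j=2\rho_j\,d\rho_j$, so the coefficient tends to zero as $\rho_j\to0$. Accordingly $\Omega$ restricts to zero on all facets over $Q_j=0$.

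These estimates hold for all $j$ simultaneously, which proves tameness and the formula. The orientations agree because multiplying some of the $h_v$ by $\var>0$ preserves the orientation of $\R^H_{>0}$.
\end{proof}

\end{document}
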